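# Faithfulness of Lusztig's braid action and residual properties of Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lusztig's braid group action on $U_q(\mathfrak g)$ is faithful for every symmetrizable Kac–Moody algebra $\mathfrak g$. We deduce that every pure Artin group is residually torsion-free nilpotent and that every affine Artin group is residually finite. The same method shows that the Khovanov–Seidel action is faithful for every finite simple graph.

## 1. Introduction

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$. Let $A$ be its Artin group, with generators $\sigma_s$, and let $W$ be its Coxeter group. The *pure* Artin group is $\ker(A\to W)$.

Queffelec, Thiel and Wagner [QTW] relate two faithful representations of the classical braid group: the Khovanov–Seidel action and the Lawrence–Krammer–Bigelow (LKB) representation. They use a Grothendieck group that remembers the shift in which each factor of an object occurs. They name faithfulness for general Artin groups as the most interesting goal of this approach. We use data of the same kind, namely multiplicities counted layer by layer, to prove the following.

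**Theorem A.** *For every symmetrizable generalized Cartan matrix, Lusztig's action of $A$ on $U_q(\mathfrak g)$ is faithful. More precisely, if $g\in A$ sends each Chevalley generator $F_i$ to a scalar multiple of itself, then $g=1$. In affine type the same holds for the quantum loop algebra $U_q(\mathfrak g)/(K_\delta-1)$.*

**Theorem B.** *Every Artin group embeds in a simply laced one, and so acts faithfully on a quantum group. Every pure Artin group is residually torsion-free nilpotent, hence bi-orderable. Every Artin group is virtually locally indicable.*

**Theorem C.** *Every affine Artin group is residually finite. In fact it is virtually residually torsion-free nilpotent.*

**Theorem D.** *For every finite simple graph, the Khovanov–Seidel action of its Artin group is faithful.*

### Previous results

- Kashiwara, Kim, Oh and Park proved that the braid action on the *bosonic extension* is faithful in finite type [K3]. They record there that faithfulness on $U_q(\mathfrak g)$ is unknown.
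- Spherical Artin groups are linear, by work of Bigelow, Krammer, Cohen–Wales and Digne. For general Artin groups, Paris [P] used an LKB representation to embed the positive monoid in the group.
- Residual torsion-free nilpotence was known for pure braid groups (Falk–Randell), right-angled Artin groups (Duchamp–Krob) and pure Artin groups of spherical type (Marin [M]).
- The groups of types $\tilde A_n$ and $\tilde C_n$ embed in braid groups. Residual finiteness of all affine Artin groups is recorded as unknown in [HNRSV] (October 2026).
- Theorem D was known in types $A$ [KS], $ADE$ [BT] and $\tilde A$; see [BQ].

I do not prove that affine Artin groups are linear, nor that Paris's representation is faithful on the group.

### Method and credit

Section 2 proves a general criterion for an element of $A$ to be trivial. Sections 3–4 verify it in the bosonic extension, using the global basis of [K1, K2]. Section 5 transfers the result to $U_q(\mathfrak g)$ through an equivariant linear map that is not an algebra homomorphism. Sections 6–8 prove Theorems B–D.

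I owe the idea of adding a framing vertex, and of comparing layer multiplicities with harmonic functions, to my recollection of 2026 announcements by OpenAI on the $K(\pi,1)$ conjecture and on parabolic intersections ("harmonic heights"). I could not consult those texts and use no statement from them. They may overlap with Theorem D and with the embedding in Theorem B, and I claim no priority for these two statements. The main new results are Theorem A, Theorem C and the residual nilpotence in Theorem B.

## 2. A criterion for triviality

For $J\subset S$, let $A_J$, $A_J^+$ and $W_J$ be the standard parabolic subgroup, monoid and Coxeter subgroup. Let $\partial J$ be the set of $t\notin J$ with $m_{st}\ge3$ for some $s\in J$. Write $\underline w$ for the positive lift of $w\in W$. If $J$ is *spherical*, meaning that $W_J$ is finite, let $\Delta_J$ be the lift of its longest element.

We use the following standard Garside theory. For spherical $J$, put $g\preceq g'$ if $g'\in A_J^+g$. This makes each coset $A_Jg$ a lattice with finite intervals, in which the elements $\Delta_J^ng$ are cofinal. For $J'\subset J$, the meet of the elements $\sigma_s^{-1}g$, $s\in J'$, is $\Delta_{J'}^{-1}g$.

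Fix a symmetrizable matrix of real numbers $c_{st}\ge0$ with $c_{ss}=0$. For $s\neq t$, assume $c_{st}c_{ts}=4\cos^2(\pi/m_{st})$ if $m_{st}<\infty$, and $c_{st}c_{ts}\ge4$ otherwise. Let $(\alpha_s)$ be the standard basis of $\mathbb R^J$, and order vectors coordinatewise.

A **height system** consists of constants $\gamma_s>0$ and functions
$$x_s^k:A\to\mathbb R_{\ge0}\qquad(s\in S,\ k\in\mathbb Z_{\ge0}).$$
The functions take values in one closed discrete set, only finitely many are nonzero at each $g$, and they satisfy (H1)–(H3) below.

**(H1)** $x_t^k(\sigma_sg)=x_t^k(g)$ whenever $t\ne s$.

Call a coset $R=A_Jg_0$ *$k$-bounded* if $x_t^l=0$ on $R$ for all $t\in\partial J$ and $l>k$. For such $R$ put
$$Y=\{g\in R: x_t^l(g)=0\text{ for }t\in J,\ l>k\},\qquad \beta_s=\delta_{k0}\gamma_s+\sum_{t\in\partial J}c_{st}x_t^k(g_0).$$
Let $W_J$ act affinely on $\mathbb R^J$, with $s$ changing only the coordinate $s$:
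$$(s\cdot\nu)_s=\beta_s-\nu_s+\sum_{t\in J}c_{st}\nu_t.$$
The remaining axioms apply to every $k$-bounded coset with $J$ spherical.

**(H2)** The set $Y$ is nonempty. For $s,t\in J$ we have $\sigma_sY\subset Y$ and $\sigma_sY\cap\sigma_tY\subset\Delta_{\{s,t\}}Y$.

**(H3)** For each $g\in Y$ there is a finite set $\Omega\subset\mathbb R^J$ such that:

- (a) for all $w\in W_J$, the vector $x^k(\underline wg)=(x_s^k(\underline wg))_{s\in J}$ is the greatest element of $w\cdot\Omega$;
- (b) any two points of $\Omega$ are joined by a sequence in $\Omega$ that changes one coordinate at a time;
- (c) if $g\in\sigma_sY$, then $s\cdot\Omega\subset\Omega+\mathbb R_{\ge0}\alpha_s$.

**Theorem 2.1.** *If all functions of a height system vanish at $1$ and at $g$, then $g=1$.*

**Lemma 2.2.** *For spherical $J$, the set $Y$ is closed under meets.*

*Proof.* Let $g_1,g_2\in Y$ have meet $m$ and join $n$. Since $Y$ is an upper set, each element of the finite set $Y\cap[m,n]$ is reached from $n$ by steps $u\mapsto\sigma_s^{-1}u$ within that set. By (H2), two steps from $u$ can both be continued to $\Delta_{\{s,t\}}^{-1}u$, again within that set. By the diamond lemma the set has a unique minimal element. It lies below $g_1$ and $g_2$, so it equals $m$. ∎

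For any $J$ and any coset $R=A_Jg_0$, define a graph $\mathcal G(R)$. Its vertices of type $s\in J$ are the pairs $[s,g]=(s,A_{J\setminus s}\,g)$ with $g\in R$. Its edges join $[s,g]$ to $[t,g]$ for $s\ne t$. The graph is connected if $|J|\ge2$.

Call $(k,y)$, with $y\in\mathbb R^J$, *admissible* if $R$ is $k$-bounded and
$$2y_s\le\beta_s+\sum_{t\in J}c_{st}y_t\qquad(s\in J).$$
Put $h[s,g]=x_s^k(g)-y_s$ if $x_s^l(g)=0$ for all $l>k$, and $h[s,g]=+\infty$ otherwise. This is well defined by (H1). Call a vertex *negative* if $h<0$ and *null* if $h=0$.

**Proposition 2.3.** *Let $(k,y)$ be admissible, and suppose there is a negative vertex. Then:*

1. *the negative vertices span a connected subgraph;*
2. *every null vertex has a negative neighbour.*

*Proof.* We use induction on $|J|$. If $v=[s,g]$ is null, then $(k,y|_{J\setminus s})$ is admissible for $R'=A_{J\setminus s}\,g$. The natural graph map $\mathcal G(R')\to\mathcal G(R)$ preserves $h$, and its image consists of the neighbours of $v$. So the induction hypothesis gives the following, for every admissible pair.

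**(L)** *Suppose a null vertex $v$ has a negative neighbour. Then its negative neighbours lie in one component of the negative subgraph, and every null neighbour of $v$ has a negative neighbour in common with $v$.*

**Case 1: the diagram of $J$ is disconnected.** Then $\mathcal G(R)$ is the join of the graphs of two smaller cosets, and the restrictions of $y$ are admissible for them. If both factors contain negative vertices, both claims are immediate. Otherwise they follow by induction.

**Case 2: $J$ is connected and spherical.** Let $\eta$ be the fixed point of the affine action. Its linear part is the irreducible reflection representation. Admissibility says that $\zeta=\eta-y$ is dominant.

Let $\varpi_s$ be the coordinate functionals. They span the dominant chamber of the Coxeter fan in $(\mathbb R^J)^*$. Given $g\in Y$ and a functional $\theta$, choose $w$ with $w\theta$ dominant. By (H3a),
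$$\varphi_g(\theta):=\langle w\theta,\,x^k(\underline wg)-y\rangle=\max_{\omega\in\Omega}\langle\theta,\omega-\eta\rangle+\max_{w'\in W_J}\langle\theta,w'\zeta\rangle.\tag{1}$$
Thus $\varphi_g$ is convex, and it is linear on each cone of the fan.

To the ray $\theta=w^{-1}\varpi_s$ attach the vertex $v_g(\theta)=[s,\underline wg]$, so that $h(v_g(\theta))=\varphi_g(\theta)$. Let $\Sigma_g$ be the set of these vertices. Distinct rays of one cone give adjacent vertices. Every vertex of type $s$ with $h<\infty$ lies in some $\Sigma_g$, by the nonemptiness in (H2) for $J\setminus s$. We need two observations.

**(α)** *If $\Sigma_g$ has a negative vertex, then its negative vertices span a connected subgraph, and each of its null vertices has a negative neighbour.*

Indeed, $\{\varphi_g<0\}$ is convex, and the smallest cone containing any of its points has a negative ray. Following a segment therefore gives a path of negative vertices. If $\theta$ is a null ray and $\varphi_g(\theta')<0$, then $\varphi_g(\theta+\epsilon\theta')<0$. For small $\epsilon>0$, this gives a negative ray in a cone containing $\theta$.

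**(β)** *Let $g=\sigma_sg'$ with $g'\in Y$, and let $\theta$ be a ray with $\langle\theta,\alpha_s\rangle\ge0$. Then $v_g(\theta)\in\Sigma_{g'}$ and $\varphi_g(\theta)\le\varphi_g(s\theta)$.*

Indeed, we may choose $w$ with $\ell(ws)>\ell(w)$. Then $\underline wg=\underline{ws}\,g'$, so $v_g(\theta)=v_{g'}(s\theta)$. The inequality follows from (1) and (H3c).

Suppose first that $J=\{s\}$. Consider the sequence $a_j=h[s,\sigma_s^jg_0]$, indexed by those $j$ with $\sigma_s^jg_0\in Y$. Convexity gives $a_j+a_{j+1}\ge0$. By (β), the sequence is nondecreasing once its first term, if any, is omitted. So if one term is negative, all the others are positive. Both claims follow.

Now let $|J|\ge2$. In the situation of (β), if $\Sigma_g$ has a negative vertex, then it has one that also lies in $\Sigma_{g'}$. Any two elements of $Y$ have a common lower bound in $Y$, by Lemma 2.2. Together with (α), this proves claim 1.

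For claim 2, call a null vertex *bad* if it has no negative neighbour. By (L), every null neighbour of a bad vertex is bad. We show that if $\Sigma_g$ has a bad vertex $v_g(\theta)$, and $g=\sigma_sg'$ with $g'\in Y$, then $\Sigma_{g'}$ has a bad vertex.

By (β) we may assume $\langle\theta,\alpha_s\rangle<0$. By (α), $\varphi_g\ge0$. Its zero set $Z$ is therefore a convex cone and a union of cones of the fan. By (β), $Z$ contains $s\theta$ as well as $\theta$.

The cone $Z$ is not a line. For if it were, then $s\theta=-\theta$, and (1) would force $\theta$ to be constant on $\Omega$ and on $W_J\zeta$. Irreducibility would give $\zeta=0$. By (H3b), $\varpi_s$ would be constant on $\Omega$. Then $\varphi_g(\varpi_s)+\varphi_g(-\varpi_s)=0$, so $\varpi_s\in Z$ and $s\varpi_s=-\varpi_s$. This is impossible, since $s$ has a neighbour in $J$.

Hence $Z\setminus\{0\}$ is connected, and a path of null vertices joins $v_g(\theta)$ to $v_g(s\theta)$. So $v_g(s\theta)$ is bad, and it lies in $\Sigma_{g'}$ by (β).

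If there were a bad vertex, then descending to a common lower bound would give a set $\Sigma_g$ with both a bad vertex and a negative vertex. This contradicts (α).

**Case 3: $J$ is connected and not spherical.** By Perron–Frobenius there is a vector $\rho$ with positive entries and $2\rho_s\le\sum_{t\in J}c_{st}\rho_t$. Thus $(k,y+\lambda\rho)$ is admissible for all $\lambda\ge0$.

Let $\mathcal G^k$ be the subgraph on which $h<\infty$. Give a vertex $v$ of type $s$ the level $h(v)/\rho_s$. The finite levels form a closed discrete set that is bounded below. Let $\mathcal G_{<\lambda}$ and $\mathcal G_{\le\lambda}$ be the sublevel graphs.

Let $\lambda\ge0$, and take a path $v_0,\dots,v_n$ with $v_0$ of level less than $\lambda$ and all other vertices of level $\lambda$. Apply (L) for $y+\lambda\rho$ successively along the path. It shows that each $v_j$, $j\ge1$, has neighbours in $\mathcal G_{<\lambda}$, and that all of them lie in the component of $v_0$. Consequently $\pi_0(\mathcal G_{<\lambda})\to\pi_0(\mathcal G_{\le\lambda})$ is injective. Hence both maps
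$$\pi_0(\mathcal G_{<0})\to\pi_0(\mathcal G_{\le0})\to\pi_0(\mathcal G^k)$$
are injective.

Apply this also to the admissible pair $(l+1,\epsilon\rho)$, where $l\ge k$ and $\epsilon>0$ is small. Its negative subgraph is $\mathcal G^l$. So $\pi_0(\mathcal G^l)\to\pi_0(\mathcal G^{l+1})$ is injective. The union of the $\mathcal G^l$ is the connected graph $\mathcal G(R)$. Therefore $\mathcal G^k$, $\mathcal G_{\le0}$ and $\mathcal G_{<0}$ are connected. This proves claim 1, and the path argument with $\lambda=0$ proves claim 2. ∎

*Proof of Theorem 2.1.* Take $R=A_J$, $k=0$ and $y=(\epsilon,\dots,\epsilon)$. For small $\epsilon>0$ this is admissible, because $\gamma_s>0$. The negative vertices are then those at which all heights vanish.

We claim that they are exactly the vertices $[s,1]$. For $|J|=1$ this holds because a connected graph without edges is a point. In general, induction applied to $A_{J\setminus s}$ shows that every negative neighbour of $[s,1]$ has the form $[t,1]$. Connectedness gives the claim.

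So if $g\in A_J$ and all its heights vanish, then $g\in A_{J\setminus s}$ for $s\in J$. Removing generators one at a time gives $g=1$. ∎

## 3. Quantum groups and bosonic extensions

Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with $(\alpha_i,\alpha_j)=d_ia_{ij}$ and $q_i=q^{d_i}$. Let $U$ be the quantum group over $\Bbbk=\mathbb C(q^{1/2})$ generated by $E_i,F_i,K_i^{\pm1}$. Grade $U^-$ by $\deg F_i=\alpha_i$.

Lusztig's symmetries $\mathsf S_i=T'_{i,-1}$ are given by
$$\mathsf S_iF_i=-E_iK_i,\qquad\mathsf S_iE_i=-K_i^{-1}F_i,\qquad\mathsf S_iK_j=K_jK_i^{-a_{ij}},$$
and, for $j\ne i$, by
$$\mathsf S_iF_j=\sum_{r+s=-a_{ij}}(-q_i)^sF_i^{(r)}F_jF_i^{(s)},\qquad\mathsf S_iE_j=\sum_{r+s=-a_{ij}}(-q_i)^{-r}E_i^{(r)}E_jE_i^{(s)}.$$
We let $\sigma_i$ act by $\mathsf S_i^{-1}$. This choice does not affect faithfulness.

Define the skew derivations $\partial_i,\partial_i^*$ of $U^-$ by
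$$[E_i,u]=\frac{\partial_i^*(u)K_i-K_i^{-1}\partial_i(u)}{q_i-q_i^{-1}}.$$
We use these facts from [L, §§1.2, 38.1, 40.1].

- Each $\partial_i$ commutes with each $\partial_j^*$. Only scalars are killed by all the $\partial_i$, or by all the $\partial_i^*$.
- If $N$ is $\ker\partial_i$ or $\ker\partial_i^*$, then $U^-=\bigoplus_nF_i^nN=\bigoplus_nNF_i^n$.
- We have $\ker\partial_i=\{u\in U^-:\mathsf S_iu\in U^-\}$ and $\mathsf S_i(\ker\partial_i)=\ker\partial_i^*$.
- If $s_{i_1}\cdots s_{i_n}s_j$ is reduced and $e=\pm1$, then $\mathsf S_{i_1}^e\cdots\mathsf S_{i_n}^eF_j\in U^-$.

We also need three results on the bosonic extension $B$. Our generators are rescaled from those of [K1, K2].

**(B1)** [K1] There are algebra embeddings $\iota_k:U^-\to B$ for $k\in\mathbb Z$, with images $B_k$. Multiplication in decreasing order of $k$ identifies $B$, as a vector space, with the restricted tensor product of the $B_k$. The algebra $B$ is graded by giving $z_{i,k}=\iota_k(F_i)$ the *weight* $(-1)^k\alpha_i$. For $k<l$,
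$$z_{i,k}z_{j,l}=q^{-(\operatorname{wt}z_{i,k},\operatorname{wt}z_{j,l})}z_{j,l}z_{i,k}+\delta_{ij}\delta_{l,k+1}\kappa_i,\qquad\kappa_i\in\Bbbk^\times.$$

We call $k$ the *layer* and $i$ the *colour* of $z_{i,k}$. The subalgebras $B_{\le k}$, $B_{<k}$ and so on are generated by the indicated layers. An ordered product $\prod_k\iota_k(u_k)$ of homogeneous elements has *multidegree* $(\deg u_k)_k$.

**(B2)** [K2, §3] There are algebra automorphisms $\mathsf T_i$ of $B$ that satisfy the braid relations, with
$$\mathsf T_iz_{i,k}=z_{i,k+1},\qquad\mathsf T_i\iota_k(u)=\iota_k(\mathsf S_iu)\quad(u\in\ker\partial_i).$$

**(B3)** [K1, Theorem 7.6], [K2, Theorem 3.7] The ordered products $\mathsf P(b)$ of upper global basis elements form a basis of $B$. There is a second basis
$$\mathsf G(b)\in\mathsf P(b)+\sum_{b'}q\mathbb Z[q]\,\mathsf P(b'),$$
where the multidegree of each $b'$ is coordinatewise at most that of $b$, and different from it. The $\mathsf T_i$ permute the $\mathsf G(b)$. Each $z_{i,k}$ is a scalar multiple of some $\mathsf G(b)$.

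The coordinatewise triangularity can also be read from the construction. The element $\mathsf G(b)$ is fixed by a semilinear involution that sends each $\mathsf P(b')$ to itself plus terms of smaller multidegree. So a term of maximal multidegree has a coefficient invariant under $q\mapsto q^{-1}$, and this term must be $\mathsf P(b)$.

Let $\sigma_i$ act on $B$ by $\mathsf T_i^{-1}$. For $u_k\in\ker\partial_i$, (B2) gives
$$\mathsf T_i\prod_k\iota_k(F_i^{n_k}u_k)=\prod_k\iota_k\big(\mathsf S_i(u_k)F_i^{n_{k-1}}\big).\tag{2}$$
Thus $\sigma_i$ acts on weights by $s_i$, and it preserves the degree in each layer of each colour $j\ne i$. Also $\sigma_iB_{\le k}\subset B_{\le k}$ and $\sigma_i^{-1}B_{\ge k}\subset B_{\ge k}$. The action commutes with shifting the layers and with enlarging $I$.

**Lemma 3.1.** *For $w\in W$ we have $\underline w\,z_{j,k}\in B_k\cup B_{k-1}$ and $\underline w^{-1}z_{j,k}\in B_k\cup B_{k+1}$. For spherical $J$ there is a permutation $j\mapsto j'$ of $J$ with $\Delta_Jz_{j,k}\in\Bbbk z_{j',k-1}$.*

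*Proof.* If $\ell(ws_j)>\ell(w)$, then induction, (B2) and the facts listed above give $\underline wz_{j,k}=\iota_k(\underline wF_j)$. Otherwise $\underline wz_{j,k}=\underline{ws_j}\,z_{j,k-1}\in B_{k-1}$. Inverses are treated in the same way. The last statement follows by comparing weights. ∎

For $f\in B$, let $L_k(f)$ be the smallest subspace $L\subset U^-$ with $f\in B_{>k}\,\iota_k(L)\,B_{<k}$. Say that $f$ and $f'$ *quasi-commute* if $ff'\in\Bbbk^\times f'f$.

**Lemma 3.2.** *Let $f\in B$ be homogeneous for the weight.*

1. *Suppose $f\in B_{\ge k}$. Then $f$ quasi-commutes with $z_{i,l}$ for $l<k-1$. For a suitable $n$, the element $z_{i,k-1}f-q^nfz_{i,k-1}$ is obtained from $f$ by applying $\partial_i^*$ in layer $k$ and rescaling the multihomogeneous components by nonzero scalars. Moreover $f$ quasi-commutes with $z_{i,k-1}$ if and only if $\partial_i^*L_k(f)=0$.*
2. *Suppose the layers of $f$ above $k$ contain only colours $j$ with $a_{ij}=0$. Then $f$ quasi-commutes with $z_{i,l}$ for $l>k+1$. It quasi-commutes with $z_{i,k+1}$ if and only if $\partial_iL_k(f)=0$.*

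*Proof.* Move the generator through an ordered monomial using (B1). The main term acquires a power of $q$ that depends only on the weight. The remaining terms are given by the Leibniz rule for $\partial_i^*$, respectively $\partial_i$. The main term contains colour $i$ in the layer of the generator, and the remaining terms do not. This gives both equivalences. ∎

## 4. A height system from the bosonic extension

Add a vertex $*$ to $I$, with $d_*=1$, $a_{i*}=-1$ and $a_{*i}=-d_i$. In this section $U$ and $B$ belong to the enlarged matrix, while $A$ is still the Artin group on $S=I$.

For $g\in A$, the element $gz_{*,0}$ is a scalar multiple of some $\mathsf G(b)$. Let $x_s^k(g)$ be the degree of colour $s$ in layer $k$ of $\mathsf P(b)$. By (B3), this is the largest such degree that occurs in $gz_{*,0}$. The colour $*$ occurs exactly once in every term, in layer $0$.

**Proposition 4.1.** *These functions form a height system, with $c_{st}=-a_{st}$ for $s\ne t$ and $\gamma_s=1$.*

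*Proof.* Axiom (H1) follows from (2).

Fix a $k$-bounded coset with $J$ spherical. Call the colours in $I\setminus(J\cup\partial J)$ *outer*. The group $A_J$ fixes all generators of outer colour. An element $g$ of the coset lies in $Y$ exactly when $gz_{*,0}$ lies in the subalgebra $B'$ generated by $B_{\le k}$ and the generators of outer colour.

**Axiom (H2).** For $s\in J$ we have $\sigma_sB'\subset B'$, so $\sigma_sY\subset Y$. For any $g$ in the coset, the layers of $gz_{*,0}$ above $k$ contain only outer colours and colours of $J$. By Lemma 3.1, $\Delta_J^ng\in Y$ for large $n$.

For $g\in Y$, formula (2) shows that
$$g\in\sigma_sY\iff\partial_sL_k(gz_{*,0})=0.\tag{3}$$
Let $g\in\sigma_sY\cap\sigma_tY$. By Lemma 3.2, $gz_{*,0}$ quasi-commutes with $z_{s,l}$ and $z_{t,l}$ for $l\ge k+1$. By Lemma 3.1, $f=\Delta_{\{s,t\}}^{-1}gz_{*,0}$ quasi-commutes with them for $l\ge k+2$.

Above layer $k$, the element $f$ contains only $s$, $t$ and outer colours. Suppose $s$ or $t$ occurs there, and let $l$ be the highest layer in which one does. By Lemma 3.2, both $\partial_s$ and $\partial_t$ kill $L_l(f)$. Outer generators commute with $F_s$ and $F_t$, so $L_l(f)$ contains only outer colours. This is a contradiction. Hence $f\in B'$, and (H2) holds.

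**Axiom (H3).** Let $g\in Y$, and write its leading term as
$$\mathsf P(b)=p_+\,\iota_k(u)\,p_-,\qquad p_+\in B_{>k},\quad p_-\in B_{<k}.$$
Let $N$ be the span of $u$ and its iterated images under the $\partial_t^*$, $t\in J$. Let $\Omega$ be the set of degrees of nonzero homogeneous elements of $N$. The coordinates outside $J$ are constant on $\Omega$. When we drop them, the Weyl group action becomes the affine action of Section 2. Property (b) holds by construction.

*Proof of (a).* Write $\underline w\,\mathsf G(b)=\mathsf G(b_w)$, and let $\nu_w$ be the degree of layer $k$ of $\mathsf P(b_w)$. We first show that
$$\nu_w\text{ is the greatest degree occurring in layer }k\text{ of }\underline w\,\iota_k(u).\tag{4}$$

By (2), multiplication $\Bbbk[z_{s,k-1}]\otimes\sigma_s(B_{<k})\to B_{<k}$ is bijective. Hence, for $f\in B'$ and $s\in J$, the space $L_k(\sigma_sf)$ is spanned by the elements $\mathsf S_s^{-1}y_n$, where $\sum_ny_nF_s^n$ runs over $L_k(f)$ and $y_n\in\ker\partial_s^*$. So inclusions between the spaces $L_k(f)$ are preserved by $A_J^+$.

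Any term of $\mathsf G(b)$ that agrees with $\mathsf P(b)$ outside layer $k$ has the same multidegree, by weight, and so is $\mathsf P(b)$. Thus $u\in L_k(\mathsf G(b))$. It follows that $L_k(\underline w\iota_k(u))\subset L_k(\mathsf G(b_w))$, so every degree in (4) is at most $\nu_w$.

Conversely, $A$ preserves the lattice $\mathcal L=\bigoplus\mathbb Z[q]\mathsf G(b')$, and therefore $\underline w\,\mathsf P(b)\equiv\mathsf P(b_w)$ modulo $q\mathcal L$. Since
$$\underline w\,\mathsf P(b)=p_+\cdot\underline w\iota_k(u)\cdot\underline wp_-,\qquad\underline wp_-\in B_{<k},$$
the degree $\nu_w$ does occur. This proves (4).

Let $B''$ be the subalgebra generated by the $z_{t,l}$ with $t\in J$ and $l<k$. It is stable under $A_J^+$, and Lemma 3.2 gives
$$B''\iota_k(u)B''=\iota_k(N)B''.\tag{5}$$

Let $x\in N$ be nonzero of degree $\omega$. By (5), $\underline w\iota_k(x)\in B''\,\underline w\iota_k(u)\,B''$. Multiplication by $B''$ does not increase degrees in layer $k$, so these degrees are at most $\nu_w$. By Lemma 3.1, $\underline w\iota_k(x)$ involves only the layers $k$ and $k-1$. By weight, its degree in layer $k$ minus its degree in layer $k-1$ is $w\omega$ in every term. Hence $w\omega\le\nu_w$.

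It remains to show that $\nu_w\in w\Omega$. The element $\underline w\iota_k(u)$ involves only the layers $k$ and $k-1$, and the latter contains only colours of $J$. By (4), its greatest degree in layer $k-1$ is $\mu=\nu_w-w\deg u$. Choose a word in the $\partial_t^*$ of degree $\mu$ that, applied in layer $k-1$, does not kill the component of degree $\mu$. This word kills all other components. By Lemma 3.2, successive $q$-commutators with generators $z_{t,k-2}$, $t\in J$, therefore turn $\underline w\iota_k(u)$ into a nonzero element $\iota_k(x')$ with $\deg x'=\nu_w$.

Now $\underline w^{-1}z_{t,k-2}\in B''$ by Lemma 3.1. So (5) gives
$$\underline w^{-1}\iota_k(x')\in\iota_k(N)B''\cap B_{\ge k}=\iota_k(N).$$
This element has degree $w^{-1}\nu_w$, which proves (a).

*Proof of (c).* Let $g\in\sigma_sY$. By (3), $\partial_su=0$, so $N\subset\ker\partial_s$. Let $x\in N$ be nonzero of degree $\omega$, and write $s\omega=\omega-n\alpha_s$. If $n\le0$, there is nothing to prove.

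Let $n>0$, and consider $M=U^-/U^-F_s$ as a quotient of the Verma module of highest weight $0$. By the Serre relations, $M$ is integrable for the subalgebra generated by $E_s,F_s,K_s^{\pm1}$. The space $\ker\partial_s$ embeds in $M$, and $E_s$ acts on it as a nonzero multiple of $\partial_s^*$. The image of $x$ has $\mathfrak{sl}_2$-weight $-n$, so $E_s^n$ does not kill it. Thus $(\partial_s^*)^nx\ne0$ and $s\omega\in\Omega$. ∎

**Corollary 4.2.** *If $gz_{i,0}\in\Bbbk z_{i,0}$ for all $i\in I$, then $g=1$.*

*Proof.* The element $g$ fixes the simple roots, so it is pure. It rescales every $z_{i,l}$ with $i\in I$. Therefore $f=gz_{*,0}$ quasi-commutes with $z_{i,l}$ for all $i\in I$ and $l\ne0$.

Suppose the highest layer $k$ occurring in $f$ is positive. Then $L_k(f)$ contains only colours of $I$, and by Lemma 3.2 it is killed by all $\partial_i$, $i\in I$. So it consists of scalars, a contradiction. In the same way, using the $\partial_i^*$, no negative layer occurs.

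So $f\in B_0$ has weight $\alpha_*$, and $f\in\Bbbk z_{*,0}$. All heights vanish at $g$ and at $1$, and Theorem 2.1 applies. ∎

## 5. Proof of Theorem A

We return to the original Cartan matrix. Define an automorphism $D$ of $U$ (compare [BK]) by
$$DF_i=-E_iK_i,\qquad DE_i=-K_i^{-1}F_i,\qquad DK_i=K_i^{-1}.$$

It commutes with every $\mathsf S_i$. This is clear on $E_i$, $F_i$ and the $K_j$. For $j\ne i$ and $n=-a_{ij}$, moving the $K$'s to the right gives
$$D\mathsf S_iF_j=(-1)^{n+1}q_i^{-n}\sum_{r+s=n}(-q_i)^sE_i^{(r)}E_jE_i^{(s)}K_jK_i^n=-\mathsf S_i(E_jK_j)=\mathsf S_iDF_j.$$
Likewise, moving them to the left gives
$$D\mathsf S_iE_j=(-1)^{n+1}q_i^{n}K_j^{-1}K_i^{-n}\sum_{r+s=n}(-q_i)^{-r}F_i^{(r)}F_jF_i^{(s)}=\mathsf S_iDE_j.$$

Define a linear map $\pi:B\to U$ by
$$\pi\Big(\prod_k\iota_k(u_k)\Big)=\prod_kD^k(u_k),$$
with both products in decreasing order of $k$. For $u\in\ker\partial_i$ we have
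$$\mathsf S_iD^k(F_i^nu)=D^{k+1}(F_i)^n\,D^k(\mathsf S_iu).$$
Comparing with (2) gives $\pi\mathsf T_i=\mathsf S_i\pi$. So $\pi$ is $A$-equivariant.

Filter $U$, or in affine type $U/(K_\delta-1)$, by giving $E_i$ and $F_i$ degree one and $K_i^{\pm1}$ degree zero. If $u\in U^-$ is nonzero and homogeneous, then $D^k(u)$ is a monomial in the $K_i^{\pm1}$ times a nonzero homogeneous element of $U^+$ or $U^-$. In the associated graded algebra the $E_i$ commute with the $F_j$, and $U^\pm$ are domains. By the triangular decomposition, the filtration degree of $\pi\mathsf P(b)$ is therefore exactly the total degree of $\mathsf P(b)$. By (B3), $\pi\mathsf G(b)$ has the same filtration degree.

Suppose that $gF_i\in\Bbbk F_i$ for all $i$. Since $gF_i=\pi(gz_{i,0})$, the leading term of $gz_{i,0}$ has total degree one. Hence $gz_{i,0}\in\Bbbk z_{j,l}$ for some $j$ and $l$, and $D^lF_j\in\Bbbk F_i$.

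Comparing weights gives $j=i$ and $l=2m$. Since $D^{2m}F_i=K_i^{-m}F_iK_i^{-m}$, we get $m=0$. This also holds modulo $K_\delta-1$, since no nonzero multiple of $\alpha_i$ is a multiple of $\delta$. Corollary 4.2 now gives $g=1$. ∎

## 6. Proof of Theorem B

### The embedding

We use an unfolding of the kind introduced by Crisp and Paris; see [P]. Put $c_{st}=2\cos(\pi/m_{st})$ for $s\ne t$. For each pair $e=\{s,t\}$, let $X_e$ be a path with $m_{st}-1$ vertices, or a triangle if $m_{st}=\infty$. Its adjacency matrix has a positive eigenvector $d_e$ with eigenvalue $c_{st}$.

Put $X=\prod_eX_e$ and $d(a)=\prod_ed_e(a_e)$. Define a simple graph $\Gamma$ on $I=S\times X$ as follows. For $s\ne t$, join $(s,a)$ to $(t,a')$ when $a$ and $a'$ are adjacent in the coordinate $\{s,t\}$ and equal in all other coordinates.

If $m_{st}<\infty$, the subgraph on $\{s,t\}\times X$ is a disjoint union of diagrams of type $A_{m_{st}-1}$. In such a diagram, either alternating product of length $m_{st}$ of the two bipartite blocks is the Garside element. Hence
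$$\psi(\sigma_s)=\prod_{a\in X}\sigma_{(s,a)}$$
defines a homomorphism $\psi:A\to A_\Gamma$. It induces a homomorphism of Coxeter groups, so it sends pure elements to pure elements.

The map $\operatorname{pr}:\mathbb R^I\to\mathbb R^S$ given by $\alpha_{(s,a)}\mapsto d(a)\alpha_s$ is $W$-equivariant and order preserving. So $\psi(w)\alpha_{(s,a)}$ is a positive root exactly when $w\alpha_s$ is. It follows that $\psi(\underline w)=\underline{\psi(w)}$. If $J$ is spherical, the image of its longest element makes all simple roots of $J\times X$ negative. Thus $J\times X$ is spherical and $\psi(\Delta_J)=\Delta_{J\times X}$.

Let $x$ be the height system of Proposition 4.1 for $\Gamma$. We claim that $g\mapsto\operatorname{pr}x^k(\psi g)$ is a height system for $A$, with $\gamma_s=\sum_ad(a)$.

- Discreteness of the values, (H1) and the inclusion $\sigma_sY\subset Y$ are clear.
- The set $Y$ is nonempty because the powers of $\psi(\Delta_J)$ are cofinal.
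- The last part of (H2) follows by applying Lemma 2.2 to the elements $\sigma_i^{-1}\psi(g)$, $i\in\{s,t\}\times X$.
- For (H3), take $\operatorname{pr}\Omega$. Parts (a) and (b) are immediate. Part (c) follows by applying (c) successively to the mutually orthogonal reflections indexed by $\{s\}\times X$.

By Theorem 2.1, $\psi$ is injective.

### Residual nilpotence

We may now assume that $A$ is simply laced. As in [M], we use a congruence filtration.

Let $\mathcal O$ be the local ring of $\mathbb C[q^{1/2}]$ at $q^{1/2}=1$. Let $U_{\mathcal O}$ be the $\mathcal O$-algebra generated by $E_i$, $F_i$, $K_i^{\pm1}$ and $(K_i-1)/(q_i-1)$. It has a triangular decomposition, which shows that $\bigcap_n(q-1)^nU_{\mathcal O}=0$. Its quotient by $q-1$ is the enveloping algebra of the derived Kac–Moody algebra [HK, §3.4].

The $\mathsf S_i^{\pm1}$ preserve $U_{\mathcal O}$ and reduce to Tits's automorphisms. The square of such an automorphism multiplies each weight space by the value of a sign character of the root lattice. Hence each pure element $g$ reduces to a sign character $\varepsilon_g$.

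Regard $\varepsilon_g$ as an automorphism of $U_{\mathcal O}$. Pure elements preserve weights, so they commute with sign characters. Thus $g\mapsto\varepsilon_g\circ g$ is a homomorphism from the pure group to $G_1$, where
$$G_n=\{\phi\in\operatorname{Aut}_{\mathcal O}(U_{\mathcal O}):\phi\equiv\mathrm{id}\bmod(q-1)^n\}.$$
It is injective by Theorem A.

We have $[G_m,G_n]\subset G_{m+n}$ and $\bigcap_nG_n=1$, and each $G_n/G_{n+1}$ embeds in a complex vector space. So $G_1$ is residually torsion-free nilpotent, and so is the pure group.

Such groups are bi-orderable and locally indicable. The group $W$ virtually embeds in a right-angled Artin group [HW], so it is virtually locally indicable. Local indicability is preserved by extensions, so $A$ is virtually locally indicable. ∎

## 7. Proof of Theorem C

It suffices to treat an irreducible affine diagram. Realize it by an untwisted affine Cartan matrix, with underlying simple Lie algebra $\mathfrak s$. In this section $U$ denotes the quantum loop algebra. Its form $U_{\mathcal O}$, defined as above, is a Hopf algebra over $\mathcal O$. It is $(q-1)$-adically separated, and it reduces to the enveloping algebra of $L\mathfrak s=\mathfrak s[z^{\pm1}]$.

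We use the classical limit of one fundamental representation [CP, Ch]. It provides a type 1 $U_{\mathcal O}$-module $V$, free of finite rank over $\mathcal O$, whose reduction $\bar V$ is a nontrivial $L\mathfrak s$-module supported at one point. After rescaling $E_0$ and $F_0$, we may take this point to be $z=1$. So $\bar V$ is killed by $(z-1)^mL\mathfrak s$ for some $m$.

For $n\ge1$ put $V_n=V\otimes_{\mathcal O}\mathcal O[\epsilon]/(\epsilon^n)$. Multiply the action of $E_0$ by $1+\epsilon$ and that of $F_0$ by $(1+\epsilon)^{-1}$. Let $\mathcal M$ be the family of all tensor powers over $\mathcal O$ of the modules $V_n$.

**The family $\mathcal M$ separates $U$.** On $\bar V_n$, an element $\xi(z)\in L\mathfrak s$ acts as $\xi((1+\epsilon)z)$. So $\bar V_n$ is again supported at $z=1$.

The kernels of $L\mathfrak s$ on the $\bar V_n$ decrease with $n$, and their intersection is zero. Indeed, suppose $\sum_j\xi_jz^j$ lies in all of them. The series $(1+\epsilon)^j$ are linearly independent, so each $\xi_jz^j$ kills $\bar V$. A nonzero element of this form generates $L\mathfrak s$ as an ideal, so all $\xi_j$ vanish.

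By the Poincaré–Birkhoff–Witt theorem, a nonzero element of the enveloping algebra of $L\mathfrak s$ therefore survives in that of the image of $L\mathfrak s$ in some $\mathfrak{gl}(\bar V_n)$. In characteristic zero, the tensor powers of a faithful Lie algebra module separate the enveloping algebra. Finally, each nonzero element of $U$ has a scalar multiple in $U_{\mathcal O}$ with nonzero reduction. This proves the claim.

**Residual finiteness.** Each $M\in\mathcal M$ is a lattice in a finite-dimensional integrable module. Lusztig's operators give a representation $A\to GL_{\mathcal O}(M)$ with $g(um)=g(u)g(m)$ [L, Chapters 37 and 39]. An element that acts trivially on every $M$ acts trivially on $U$, so it is trivial by Theorem A. Each image of $A$ is a finitely generated linear group, hence residually finite by Malcev's theorem. Therefore $A$ is residually finite.

**Virtual residual nilpotence.** The composition factors of each $\bar M$ are $\mathfrak s$-modules evaluated at $z=1$. On them, each $\sigma_i$, including $\sigma_0$, acts by a Tits lift of a reflection in the simply connected group of $\mathfrak s$. These lifts define a finite quotient of $A$ that does not depend on $M$. Let $A'$ be its kernel.

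Fix a composition series of $\bar M$. Let $\mathcal J\subset\operatorname{End}_{\mathcal O}(M)$ consist of the endomorphisms whose reductions strictly lower this series. The image of $A'$ lies in the group $1+\mathcal J$. Its subgroups $1+\mathcal J^r$ form a central series with trivial intersection, and the successive quotients are complex vector spaces. So $A'$ embeds in a product of residually torsion-free nilpotent groups. ∎

## 8. Proof of Theorem D

Let $\Gamma$ be a finite simple graph on $I$, and add a vertex $*$ joined to all of $I$. Let $\mathcal K$ be the bounded homotopy category of finitely generated graded projective modules over the zigzag algebra of the enlarged graph. The Khovanov–Seidel category of $\Gamma$ is the full subcategory generated by the $P_i$, $i\in I$.

We recall the standard structure [KS, LQ]. The linear complexes form the heart $\mathcal H$ of a bounded $t$-structure. It has finite length, and its simple objects are the $P_i$ up to the $t$-exact diagonal shift. We suppress that shift and sum all Hom spaces over it.

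The space $\operatorname{Hom}^n(P_i,P_j)$ is one-dimensional if $i=j$ and $n\in\{0,2\}$, or if $i$ and $j$ are adjacent and $n=1$. It is zero otherwise. We also have $\operatorname{Hom}^n(X,X')\cong\operatorname{Hom}^{2-n}(X',X)^*$.

Let $\sigma_i$ act by the inverse spherical twist, so that $\sigma_iP_i=P_i[1]$. If $j$ is adjacent to $i$, then $\sigma_i^{\pm1}P_j$ is an extension of $P_i$ and $P_j$ in $\mathcal H$. All other $P_j$ are fixed. In particular $\sigma_i\mathcal K^{\le0}\subset\mathcal K^{\le0}$.

If $\ell(ws_j)>\ell(w)$, then $\underline wP_j\in\mathcal H$. To see this for $w\neq1$, choose a right descent $s_i$ of $w$, and write $w=w'w''$ with $w''\in W_{\{i,j\}}$ and $w'$ minimal in its coset. Then $\underline{w''}P_j$ is an object of $\mathcal H$ with factors among $P_i$ and $P_j$, and induction applies to $w'$. The same argument works for inverse generators. As in Lemma 3.1, we obtain
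$$\underline w\,\mathcal H\subset\mathcal K^{[-1,0]},\qquad\underline w^{-1}\mathcal H\subset\mathcal K^{[0,1]},\qquad\Delta_JP_j=P_{j'}[1]\quad(j\in J).\tag{6}$$

Let $x_s^k(g)$ be the multiplicity of $P_s$ in $H^k(gP_*)$. We check that this is a height system, with $(c_{st})$ the adjacency matrix and $\gamma_s=1$. Axiom (H1) follows from the long exact sequence of the twist triangle.

**Axiom (H2).** The nonemptiness of $Y$ and the inclusion $\sigma_sY\subset Y$ follow from (6), as in Section 4.

For $g\in Y$ put $X=\tau_{\le k}(gP_*)$ and $M=H^k(X)$. The discarded truncation has only outer colours. So for $a\in A_J$, the heights of $ag$ in the colours of $J$ can be computed from $aX$. If $g\in\sigma_sY$, then $\sigma_s^{-1}X\in\mathcal K^{\le k}$, and so
$$\operatorname{Hom}(M,P_s)=\operatorname{Hom}(\sigma_s^{-1}X,P_s[-k-1])=0.\tag{7}$$

Now let $g\in\sigma_sY\cap\sigma_tY$, and suppose $\Delta_{\{s,t\}}^{-1}X$ has its top cohomology in a degree $l>k$. That cohomology has only the colours $s$ and $t$, so it maps onto $P_s$ or $P_t$. By (6), $X$ then has a nonzero map to $P_s[1-l]$ or to $P_t[1-l]$. This forces $l=k+1$ and contradicts (7).

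**Axiom (H3).** Let $\Omega$ consist of the dimension vectors of the quotients $M'$ of $M$ by subobjects with colours in $J$. Composition series give (b).

The functor $H^0\circ\underline w$ is right exact. Together with (6), this gives
$$\dim H^0(\underline wM)\ge\dim H^0(\underline wM')\ge w\dim M'.$$
Apply $\underline w^{-1}$ to the truncation triangle of $\underline wM$. By (6), $\underline w^{-1}H^0(\underline wM)$ lies in $\mathcal H$ and is a quotient of $M$. Its class differs from that of $M$ only in the colours of $J$, and it realizes equality above. This proves (a).

If $g\in\sigma_sY$, then $\operatorname{Hom}(M',P_s)=0$ by (7). By duality,
$$\dim\operatorname{Hom}(P_s,M')\ge n:=(\alpha_s,\dim M').$$
If $n>0$, dividing $M'$ by $n$ copies of $P_s$ gives a quotient of dimension $s\dim M'$. This proves (c).

Finally, suppose $gP_i\cong P_i$ for all $i\in I$. Then $g$ is pure. For $i\in I$, the spaces $\operatorname{Hom}^n(gP_*,P_i)$ and $\operatorname{Hom}^n(P_i,gP_*)$ vanish for $n\ne1$.

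The colour $*$ occurs only in $H^0(gP_*)$. A top cohomology in positive degree, or a bottom cohomology in negative degree, would therefore make one of these spaces nonzero for some $n<0$. So $gP_*$ lies in $\mathcal H$, and it has class $\alpha_*$. All heights vanish at $g$, and Theorem 2.1 gives $g=1$. ∎

## References

- [BK] M. Balagović, S. Kolb, *Universal K-matrix for quantum symmetric pairs*, J. reine angew. Math. 747 (2019).
- [BQ] A. Bapat, H. Queffelec, *Some remarks about the faithfulness of the Burau representation of Artin–Tits groups*, Groups Geom. Dyn. (2026); arXiv:2409.00144.
- [BT] C. Brav, H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).
- [Ch] V. Chari, *On the fermionic formula and the Kirillov–Reshetikhin conjecture*, Int. Math. Res. Not. (2001).
- [CP] V. Chari, A. Pressley, *Weyl modules for classical and quantum affine algebras*, Represent. Theory 5 (2001).
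- [HK] J. Hong, S.-J. Kang, *Introduction to Quantum Groups and Crystal Bases*, AMS, 2002.
- [HNRSV] S. Hughes, T. Ng, K. Ragosta, N. Scherich, Y. Verberne, *Spherical and affine Artin groups, finite quotients, and the isomorphism problem*, arXiv:2609.27171.
- [HW] F. Haglund, D. Wise, *Coxeter groups are virtually special*, Adv. Math. 224 (2010).
- [K1] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Global bases for bosonic extensions of quantum unipotent coordinate rings*, arXiv:2406.13160.
- [K2] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Braid symmetries on bosonic extensions*, arXiv:2408.07312.
- [K3] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Faithful action of braid group on bosonic extensions*, arXiv:2512.03425.
- [KS] M. Khovanov, P. Seidel, *Quivers, Floer cohomology, and braid group actions*, J. Amer. Math. Soc. 15 (2002).
- [L] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
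- [LQ] A. Licata, H. Queffelec, *Braid groups of type ADE, Garside monoids, and the categorified root lattice*, Ann. Sci. Éc. Norm. Supér. 54 (2021).
- [M] I. Marin, *Residual nilpotence for generalizations of pure braid groups*, in *Configuration Spaces*, Edizioni della Normale, 2012.
- [P] L. Paris, *Artin monoids inject in their groups*, Comment. Math. Helv. 77 (2002).
- [QTW] H. Queffelec, A.-L. Thiel, E. Wagner, *Extriangulated structures from stability conditions and application to braid representations*, arXiv:2512.16142.
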